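\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bW}{\mathbf{W}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\rej}{rej}
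\DeclareMathOperator{\view}{view}
\DeclareMathOperator{\poly}{poly}
\newcommand{\preview}[3]{\medskip\noindent\textbf{Theorem \ref{#1}} (#2). \textit{#3}\medskip}

\title{From Testing to Estimation via Random Submatrices\\ of Polynomial Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bakshi, Chepurko and Jayaram showed that a small random principal submatrix reveals whether a bounded matrix is positive semi-definite (PSD) or far from it. We prove that a testing theorem of this kind, for any property, implies a distance estimation theorem at polynomial cost. If a permutation-invariant property of matrices with $b$-bit entries has an $\eps$-tester making $Q$ queries, then the distance to the property can be estimated within $2\eps$ from a random principal submatrix with $\tilde O(Q^9b^4/\eps^8)$ rows. For graphs, this settles the question of whether the Fischer--Newman theorem holds with polynomial loss. The best previous loss we know of is doubly exponential.

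We also prove that attaching a certificate to every entry of the input saves a submatrix tester at most a polynomial amount. This is a polynomial form of the Lov\'asz--Vesztergombi theorem on non-deterministic testing. Both results hold for tensors and hypergraphs of every fixed order, and the first extends to convex properties of real matrices such as the PSD cone. They follow from one theorem: the optimum of a local optimization problem whose unknown is a whole matrix or tensor is preserved on a random index set of polynomial size. The proof uses entropy and no regularity lemma.
\end{abstract}

\section{Introduction}

Many global properties of a large matrix can be seen in a small random piece of it. Positive semi-definiteness is a basic example. Let $\bA$ be a symmetric $n\times n$ matrix with entries in $[-1,1]$, at squared Frobenius distance at least $\eps n^2$ from the PSD cone. Bakshi, Chepurko and Jayaram \cite{BCJ} proved that a random principal submatrix with $\tilde O(1/\eps^2)$ rows is then unlikely to be PSD.\footnote{The notation $\tilde O$ hides powers of $\log(2/\eps)$, and $O_r$ hides constants depending only on $r$.} Nenadov and Verlinde \cite{NV} reduced this to $O(1/\eps)$ rows.

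The applications that motivate such theorems usually ask for more. Data are noisy, so one wants to know \emph{how far} the input is from the property. In semi-definite programming the matrix is an unknown, so one wants to know whether a suitable matrix \emph{exists}. A tester answers neither question. For the spectral distance to the PSD cone, estimation was achieved by a separate line of work on eigenvalues of random submatrices \cite{BDDMR,SW}. For graph properties, general theorems turn a tester into an answer to both questions \cite{FN,LV}, but all versions known to us lose at least an exponential. This leaves the following question, whose graph case is studied in \cite{HKLLS,FR,GKS}.

\begin{quote}
\centering
\emph{If a property can be tested from a small random submatrix, can the distance to it be estimated from a polynomially larger one?}
\end{quote}

\noindent We show that the answer is yes.

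\paragraph{The Testing Models.}
Let $V=[n]$, and let $\Sigma$ be an alphabet with a metric $\rho\le 1$. The main examples are a finite alphabet with the Hamming metric, and $[-1,1]$ with $\rho(x,y)=|x-y|/2$. An \emph{array of order $r$} on $U\subseteq V$ is a map $\bA:U^r\to\Sigma$, so matrices are the case $r=2$. Its restriction to $K^r$ is written $\bA_K$. The distance $\dist(\bA,\bB)$ is the average of $\rho(\bA(x),\bB(x))$ over tuples $x$ with distinct coordinates. A property $\cP$ is a nonempty set of arrays, and $\bA$ is \emph{$\eps$-far} from it if $\dist(\bA,\cP)\ge\eps$.

A \emph{submatrix algorithm of size $q$} draws a uniformly random $q$-set $K\subseteq V$, sees $K$ and $\bA_K$, and gives a possibly randomized answer. An \emph{$\eps$-tester} accepts members of $\cP$ with probability at least $2/3$, and accepts $\eps$-far arrays with probability at most $1/3$. Algorithms may depend on $n$ and $\eps$. If $\cP$ is invariant under permutations of $V$, any adaptive tester with $Q$ queries gives a submatrix tester of size $rQ$ (Fact~\ref{fact:canon}).

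\begin{problem}[Distance Estimation]\label{prob:est}
Given a submatrix $\eps$-tester for $\cP$, estimate $\dist(\bA,\cP)$ within $O(\eps)$ for an arbitrary input $\bA$.
\end{problem}

\begin{problem}[Removing a Certificate]\label{prob:cert}
An \emph{$\eps$-verifier} for $\cP$ is a submatrix algorithm run on a pair $(\bA,\bW)$, where the certificate $\bW$ is a second array of order $r$. If $\bA\in\cP$, some $\bW$ is accepted with probability at least $2/3$. If $\bA$ is $\eps$-far, every $\bW$ is accepted with probability at most $1/3$. Given an $\eps$-verifier, construct an $\eps$-tester.
\end{problem}

\subsection{Our Contributions}

We state the results here for matrices. The theorems in the body cover every fixed order $r$, again with polynomial bounds.

\preview{thm:est}{Testing Implies Estimation}{If a property of matrices with $b$-bit entries has a submatrix $\eps$-tester of size $q$, then a submatrix algorithm of size $\tilde O(q^9b^4/\eps^8)$ estimates the distance to it within $2\eps$, with probability $9/10$.}

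In particular, every graph or hypergraph property that is testable with $\poly(1/\eps)$ queries is estimable with $\poly(1/\eps)$ queries. The given tester may be adaptive and have two-sided error. If the property is hereditary and the tester just checks it on the sample, then the distance of the sample from the property is itself a good estimate.

\preview{thm:cert}{Certificates Can Be Removed}{If a property of matrices has an $\eps$-verifier of size $q$ whose certificates have $b$-bit entries, then it has a submatrix $\eps$-tester of size $O(q^9b^4)$.}

Here the entries of the input may be arbitrary real numbers. Both theorems come from a result about \emph{local programs}. In such a program one chooses a matrix $\bW$ to maximize the average, over $q$-sets $K$, of an arbitrary payoff $\varphi(K,\bW_K)\in[0,1]$.

\preview{thm:main}{Subsampling with Matrix Unknowns}{If the unknown matrix has $b$-bit entries, then restricting a local program to $O(q^9b^4/\eta^8)$ random indices changes its optimum by at most $\eta$, with probability $99/100$. For unknowns of order $r$ the bound is $O_r\big(q\,(q^rb/\eta^2)^{2^r}\big)$.}

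Some polynomial loss is unavoidable. Section~\ref{sec:lb} gives a property with $b=O(\log q)$ for which estimation needs size $\Omega(q^2/\log q)$, and one with $q=O(1)$ for which it needs size $\Omega(b)$.

\paragraph{A Remark on Running Time.}
Our bounds concern samples and queries. The algorithms solve the sampled program by exhaustive search. A general polynomial-time conversion would imply $\mathsf{NP}\subseteq\mathsf{BPP}$, since bipartiteness is testable in time $\poly(1/\eps)$ and its distance is given by the maximum cut.

\subsection{Connections to Optimization and Graph Theory}

The dependence on the alphabet is polylogarithmic, so real entries can be rounded very finely. This lets us treat convex properties in the bounded entry model of \cite{BCJ} (Theorem~\ref{thm:convex}). For the PSD cone we obtain Corollary~\ref{cor:sdp}. It says that the minimum, over bounded PSD matrices, of an average of Lipschitz losses on $s\times s$ principal submatrices is preserved within $\eps$ on $\poly(s/\eps)$ random indices. This covers entrywise $\ell_1$ distance, missing entries, and penalties for violated triangle inequalities. For this particular cone one could also work with Gram vectors. Our argument needs no such representation.

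For graphs, Theorem~\ref{thm:est} turns every polynomial removal lemma into a polynomial sampling theorem for edit distance. For example, it applies to all semi-algebraic graph properties, which were shown to be polynomially testable in \cite{GS17}. Since submatrix algorithms see the names of their indices, it also applies to ordered graphs.

\subsection{Related work}

\paragraph{Testing versus estimation.}
Dense graph testing was introduced in \cite{GGR}, and tolerant testing in \cite{PRR}. Fischer and Newman \cite{FN} proved that every testable graph property is estimable, with a tower-type loss. Hoppen et al.\ \cite{HKLLS} obtained a doubly exponential loss for hereditary properties. Fiat and Ron \cite{FR} gave polynomial estimators for several specific properties. The best general bounds we know are due to Gishboliner, Kushnir and Shapira \cite{GKS}, who highlight the problem of polynomial loss. Their loss is exponential for hereditary properties and doubly exponential in general. Qualitative versions are known for hypergraphs \cite{JKKO} and ordered structures \cite{BF}. For strings with unrestricted queries, testing does not imply estimation \cite{FF}.

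\paragraph{Non-deterministic testing.}
Lov\'asz and Vesztergombi \cite{LV} considered graph properties obtained from a testable property of colored digraphs by forgetting colors and orientations. The tester for the colored property is then a verifier as in Problem~\ref{prob:cert}. They proved that such properties are testable, with no explicit bound. Gishboliner and Shapira \cite{GS14} gave a tower-type bound. Karpinski and Mark\'o \cite{KM1,KM2} gave a triply exponential bound for graph parameters, and towers of height growing with $r$ for hypergraphs.

\paragraph{Subsampling and conditioning.}
Local programs of order one are dense constraint satisfaction problems. Their subsampling is well studied \cite{AFKK,BHHS}, and Bernasconi et al.\ \cite{BCCFM} recently gave bounds polynomial in the arity and in the logarithm of the alphabet size. Our contribution is the case $r\ge2$.

The proof builds on two known ideas. The first is that conditioning on a few random coordinates makes the others nearly independent, by an entropy argument \cite{Mon,RT,MR}. Tao \cite{Tao} used entropy in a related way to prove the regularity lemma. The second is to describe a vertex by its relation to random reference vertices. This underlies the Aldous--Hoover theorem \cite{Ald} and its use in testing by Austin and Tao \cite{AT}. We apply these ideas to the \emph{optimal solution of a random sample}, and use the resulting conditional law to define a new program of lower order.

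\subsection{Technical Overview}

Consider a local program with a matrix unknown and a random $k$-set $S$. A good solution on $V$ restricts to a good solution on $S$. The difficulty is to rule out overfitting on $S$. A solution on $S$ has $bk^2$ bits and the sample has only $k$ indices, so a union bound fails. Earlier proofs transfer a regular partition between $S$ and $V$. Such partitions have exponentially many parts, and the sample must be large enough to represent them.

\paragraph{Predicting one entry.}
Fix an optimal solution $F_S$ for every $S$. Let $h(t)$ be the entropy of the value of $F_S$ on a random pair $\{u,v\}$, given all its other values on $u$, $v$ and $t$ random \emph{anchors}. The names of these $t+2$ indices are revealed, and the rest of $S$ is hidden. Since $0\le h\le O(b)$, there is a polynomially bounded $t$ for which $h(t)-h(t+q-2)$ is much smaller than $1/q^2$. For this $t$, the values on the pairs of a random $q$-set can be redrawn independently, each from its own conditional law, with little effect on the payoff.

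\paragraph{Lowering the order.}
That conditional law is a single rule, defined for all pairs in $V$. It takes labels of $u$ and $v$, namely their values towards the anchors, together with the values among the anchors. It returns a value for $\{u,v\}$. Composing the payoff with the rule gives a program whose unknowns sit on single indices. There are exponentially many possible labels, but the sample need not represent them, because the rule is defined by averaging over all samples and is used only in the analysis.

Repeating the step leaves a program whose only unknown is one string of polynomial length. For that program a union bound works.

\section{Preliminaries}

Random subsets of a given size are uniform. Whenever a prescribed sample size exceeds $n$, we take the whole of $V$, and the claims are then trivial. We assume $b\ge1$, $q\ge r$ and $\eps,\eta\in(0,1]$.

Entropy $H$ and relative entropy $D$ are measured in bits. We use the chain rule and the fact that conditioning does not increase entropy. We use Pinsker's inequality in the weak form $|\E_\mu f-\E_\nu f|\le\sqrt{D(\mu\|\nu)}$, for $f$ with values in $[0,1]$.

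\begin{fact}\label{fact:couple}
Let $Mq\le k\le n$. Draw independent $q$-sets $K_1,\dots,K_M\subseteq V$, and then a uniform $k$-set $S$ containing their union. Then $S$ is a uniform $k$-set, and given $S$, each $K_i$ is a uniform $q$-subset of $S$.
\end{fact}
\begin{proof}
The law of $(K_i,S)$ is invariant under permutations of $V$, and these act transitively on nested pairs of the given sizes.
\end{proof}

By drawing $(K_1,\dots,K_M)$ from its conditional law given $S$, a submatrix algorithm of size at least $Mq$ can simulate $M$ independent runs of one of size $q$.

\begin{fact}\label{fact:conc}
If a function $f$ of $k$-sets changes by at most $c$ when one element is replaced, then $\Pr[|f(S)-\E f(S)|>\lambda]\le 2\exp(-\lambda^2/(2kc^2))$.
\end{fact}
\begin{proof}
Reveal $S$ in random order. The completions of two choices of the next element are coupled by transposing those choices, which replaces at most one element of $S$. So the Doob martingale has increments at most $c$, and Azuma's inequality applies.
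\end{proof}

\begin{fact}[see \cite{GT}]\label{fact:canon}
If a permutation-invariant property of arrays of order $r$ has an adaptive $\eps$-tester with $Q$ queries, then it has a submatrix $\eps$-tester of size $rQ$.
\end{fact}
\begin{proof}
Run the tester on a uniformly permuted copy of the input. It touches at most $rQ$ indices. Generate the permutation as needed, sending each new index to the next element of a randomly ordered random $rQ$-set.
\end{proof}

\section{Subsampling Local Programs}

It is convenient to put the unknowns on subsets of $V$, including the empty set.

\begin{definition}[Local Program]
A \emph{local program} $\varphi$ on $V$, of order $r\ge0$ and arity $q\ge\max\{r,1\}$, has finite nonempty alphabets $\Sigma_0,\dots,\Sigma_r$. A \emph{labeling} $F$ of $U\subseteq V$ assigns a label $F(e)\in\Sigma_{|e|}$ to every $e\subseteq U$ with $|e|\le r$. The program specifies a payoff $\varphi(K,F)\in[0,1]$ for every $q$-set $K$ and every labeling $F$ of $K$. For $|U|\ge q$ and $q\le k\le|V|$, put
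\[
\val_\varphi(U)=\max_F\ \E_{K\in\binom Uq}\,\varphi(K,F|_K),
\qquad
\gap_k(\varphi)=\E_{S\in\binom Vk}\val_\varphi(S)-\val_\varphi(V),
\]
where $F$ ranges over labelings of $U$.
\end{definition}

Restricting an optimal labeling of $V$ shows that $\gap_k(\varphi)\ge0$. We bound the gap from above by induction on the order.

\subsection{Warm-up: Order Zero}

\begin{lemma}\label{lem:zero}
If $\varphi$ has order $0$ and $|\Sigma_0|\le2^\beta$, then $\gap_k(\varphi)\le\sqrt{\beta q/k}$.
\end{lemma}
\begin{proof}
A labeling is a single symbol $w\in\Sigma_0$. Apply Fact~\ref{fact:couple} with $M=\lfloor k/q\rfloor\ge k/(2q)$. Then
\[
\E\val_\varphi(S)
=\E\max_w\ \E\Big[\frac1M\sum_{i=1}^M\varphi(K_i,w)\,\Big|\,S\Big]
\le\E\max_w\frac1M\sum_{i=1}^M\varphi(K_i,w).
\]
For each $w$, the summands are independent, lie in $[0,1]$, and have mean at most $\val_\varphi(V)$. By Hoeffding's lemma and the maximal inequality for subgaussian variables, the right side is at most $\val_\varphi(V)+\sqrt{\ln|\Sigma_0|/(2M)}$.
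\end{proof}

\subsection{Lowering the Order}

\begin{lemma}[Order Reduction]\label{lem:reduce}
Let $\varphi$ have order $r\ge1$ and arity $q$, with $|\Sigma_r|\le2^\beta$. Let $m\ge1$ be an integer with $qm\le k\le n$. Then there are a set $R\subseteq V$ with $|R|\le q(m-1)$, and a program $\psi$ on $V\setminus R$ of order $r-1$ and arity $q$, with alphabets
\begin{equation}\label{eq:alph}
\Sigma'_i=\prod_{g\subseteq R,\ |g|\le r-i}\Sigma_{i+|g|}\qquad(0\le i\le r-1),
\end{equation}
such that
\[
\gap_k(\varphi)\le\gap_{k-|R|}(\psi)+\sqrt{\frac{q^r\beta}{m}}+\frac{q^2m}{k}.
\]
\end{lemma}

\begin{proof}
Fix an optimal labeling $F_S$ of every $k$-set $S$.

\paragraph{Step 1: choosing the number of anchors.}
For $0\le t\le k-r$, consider the following experiment. Draw a $k$-set $S$, a $t$-set $R\subseteq S$, and an $r$-set $e\subseteq S\setminus R$. Define
\[
\view(R,e)=\Big(R,\ e,\ \big(F_S(f)\big)_{f\subseteq R\cup e,\ |f|\le r,\ f\ne e}\Big),
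\qquad
h(t)=H\big(F_S(e)\mid\view(R,e)\big).
\]
The set $S$ is not part of the view. We have $0\le h(t)\le\beta$ and $m(q-r)\le k-r$. By telescoping, some $t=j(q-r)$ with $0\le j<m$ satisfies
\begin{equation}\label{eq:flat}
h(t)-h(t+q-r)\le\beta/m.
\end{equation}
Fix this $t$, and note that $t\le q(m-1)$ and $t+q\le k$. Let $p(\cdot\mid v)$ be the conditional law of $F_S(e)$ given $\view(R,e)=v$ in the experiment with $t$ anchors. For views of probability zero, choose $p(\cdot\mid v)$ arbitrarily.

\paragraph{Step 2: redrawing the top labels.}
Draw $S$ and $R$ as above, and then a $q$-set $K\subseteq S\setminus R$. List the $r$-subsets of $K$ lexicographically as $e_1,\dots,e_N$, where $N=\binom qr$. Put $Z_j=F_S(e_j)$ and $Z=(Z_1,\dots,Z_N)$. Let $Y$ consist of $R$, $K$, and the labels that $F_S$ gives to all subsets of $R\cup K$ other than $e_1,\dots,e_N$. Then $Y$ determines every $\view(R,e_j)$, and hence the product law
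\[
\nu_Y=\bigotimes_{j=1}^N p\big(\cdot\mid\view(R,e_j)\big).
\]
Let $\mu_Y$ be the true law of $Z$ given $Y$. Let $I$ be uniform in $[N]$ and independent of everything else. The triple $(S,R,e_I)$ is distributed as in the experiment with $t$ anchors, so
\begin{equation}\label{eq:kl}
\E\,D(\mu_Y\|\nu_Y)
=\sum_{j=1}^N\E\log_2\frac1{p(Z_j\mid\view(R,e_j))}-H(Z\mid Y)
=Nh(t)-H(Z\mid Y).
\end{equation}
Write $Z_{-j}$ for $Z$ with its $j$th coordinate omitted. By the chain rule,
\[
H(Z\mid Y)\ge\sum_{j=1}^N H(Z_j\mid Y,Z_{-j})=N\cdot H(Z_I\mid Y,I,Z_{-I}).
\]
Put $R'=R\cup(K\setminus e_I)$. The triple $(S,R',e_I)$ is distributed as in the experiment with $t+q-r$ anchors. The variables $(Y,I,Z_{-I})$ and $(R,\view(R',e_I))$ determine each other. Given $(S,R',e_I)$, the set $R$ is a uniform $t$-subset of $R'$. So $R$ is independent of $Z_I$ given $\view(R',e_I)$, and therefore
\[
H(Z_I\mid Y,I,Z_{-I})=h(t+q-r).
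\]
With \eqref{eq:flat} and \eqref{eq:kl}, this gives $\E\,D(\mu_Y\|\nu_Y)\le N\beta/m\le q^r\beta/m$.

Let $\widehat F$ be the labeling of $K$ obtained from $F_S|_K$ by replacing $Z$ with a sample from $\nu_Y$. The payoff $\varphi(K,F_S|_K)$ is a function of $(Y,Z)$. Its mean is $\E\val_\varphi(S)$, because $K$ is a uniform $q$-subset of $S$. By the inequalities of Pinsker and Jensen,
\begin{equation}\label{eq:redraw}
\E\val_\varphi(S)\le\E\,\varphi(K,\widehat F)+\sqrt{q^r\beta/m}.
\end{equation}

\paragraph{Step 3: the new program.}
For each $t$-set $R$ we define a program $\psi_R$ on $V\setminus R$ with the alphabets \eqref{eq:alph}. Let $G$ be a labeling of $U\subseteq V\setminus R$ with these alphabets. Read the $g$-coordinate of $G(f)$ as an old label for $f\cup g$. In this way $G$ is exactly an assignment of old labels to all subsets of $R\cup U$ of size at most $r$, except the $r$-subsets of $U$. In particular, $G$ specifies a view for each $r$-set $e\subseteq U$.

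Define the \emph{completion} of $G$ by drawing the label of each such $e$ independently from $p$, given its view, and then discarding the labels of sets that meet $R$. This is a random labeling of $U$ for $\varphi$. For a labeling $G$ of a $q$-set $K$, let $\psi_R(K,G)$ be the expected $\varphi$-payoff of its completion.

The view of $e$ depends only on the restriction of $G$ to $e$. So completing and then restricting to $K$ gives the same law as restricting and then completing. It follows that the $\psi_R$-payoff of any labeling of $V\setminus R$ is the expected $\varphi$-payoff of its completion. Hence
\begin{equation}\label{eq:global}
\val_{\psi_R}(V\setminus R)\le\val_\varphi(V\setminus R)\le\val_\varphi(V)+qt/n.
\end{equation}
For the second inequality, extend a labeling of $V\setminus R$ arbitrarily, and note that a random $q$-set meets $R$ with probability at most $qt/n$.

Now return to the experiment of Step 2. Given $(S,R)$, the labeling $F_S$ induces a labeling $G$ of $S\setminus R$ for $\psi_R$. The set $K$ is uniform in $S\setminus R$, and $\widehat F$ is the completion of $G|_K$. Thus
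\[
\E\,\varphi(K,\widehat F)\le\E\val_{\psi_R}(S\setminus R).
\]
Given $R$, the set $S\setminus R$ is a uniform $(k-t)$-subset of $V\setminus R$. Fix $R$ to maximize the conditional expectation of the right side, and put $\psi=\psi_R$. Then
\[
\E\,\varphi(K,\widehat F)\le\val_\psi(V\setminus R)+\gap_{k-t}(\psi).
\]
Combining this with \eqref{eq:redraw}, \eqref{eq:global} and $qt/n\le q^2m/k$ proves the lemma.
\end{proof}

\subsection{The Main Theorem}

The reduction makes labels of small sets longer than labels of large sets. The induction hypothesis allows for this.

\begin{proposition}\label{prop:gap}
For every $r\ge0$ there is a constant $c_r$ with the following property. Let $\varphi$ have order $r$ and arity $q$, and let $\beta\ge1$ satisfy $\log_2|\Sigma_i|\le\beta^{r-i+1}$ for all $i$. If $n\ge k\ge c_r\,q\,(q^r\beta/\eta^2)^{2^r}$, then $0\le\gap_k(\varphi)\le\eta$.
\end{proposition}
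\begin{proof}
Lemma~\ref{lem:zero} gives $c_0=1$. For $r\ge1$ put
\[
c_r=30+c_{r-1}\big(90(r+1)\big)^{2^{r-1}},\qquad
\Delta=q^r\beta/\eta^2,\qquad m=\lceil9\Delta\rceil,\qquad T=qm.
\]
Then $\beta\le T\le10q\Delta\le k$, so Lemma~\ref{lem:reduce} applies. Its two error terms satisfy
\[
\sqrt{q^r\beta/m}\le\eta/3,
\qquad
\frac{q^2m}{k}\le\frac{10q^2\Delta}{30q\Delta^2}=\frac{q}{3\Delta}\le\eta/3.
\]
Put $\beta'=(r+1)T\beta$. For $i\le r-1$, the alphabets of $\psi$ satisfy
\[
\log_2|\Sigma'_i|\le\sum_{l=0}^{r-i}T^l\beta^{r-i-l+1}\le(r+1)T^{r-i}\beta\le(\beta')^{r-i}.
\]
This is the hypothesis for order $r-1$. Moreover $q^{r-1}\beta'/(\eta/3)^2\le90(r+1)\Delta^2$, and
\[
k-|R|\ge k-10q\Delta\ge c_{r-1}\,q\,\big(90(r+1)\Delta^2\big)^{2^{r-1}}.
\]
By induction $\gap_{k-|R|}(\psi)\le\eta/3$, and so $\gap_k(\varphi)\le\eta$.
\end{proof}

For a sufficiently large constant $C_r$, define
\[
\kappa_r(q,b,\eta)=\Big\lceil C_r\,q\,\big(q^rb/\eta^2\big)^{2^r}\Big\rceil.
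\]
In particular, $\kappa_2(q,b,\eta)=O(q^9b^4/\eta^8)$.

\begin{theorem}\label{thm:main}
Let $\varphi$ be a local program of order $r\ge1$ and arity $q$, whose alphabets have at most $2^b$ symbols. If $S$ is a random $k$-set with $k\ge\kappa_r(q,b,\eta)$, then
\[
\Pr\big[\,|\val_\varphi(S)-\val_\varphi(V)|>\eta\,\big]\le2\exp\Big(-\frac{\eta^2k}{8q^2}\Big)\le\frac1{100}.
\]
\end{theorem}
\begin{proof}
Proposition~\ref{prop:gap}, with $\beta=b$, gives $0\le\gap_k(\varphi)\le\eta/2$. An element of $S$ lies in a $q/k$ fraction of its $q$-subsets. So replacing it changes $\val_\varphi(S)$ by at most $q/k$. Apply Fact~\ref{fact:conc} with $\lambda=\eta/2$, and use $k\ge C_rq^2/\eta^2$.
\end{proof}

Because the bound is polynomial in the arity, it can be iterated.

\begin{corollary}[Alternation]
Fix $r$ and $d$. Let the payoff depend on $d$ labelings, and define the value by any fixed sequence of $d$ maxima and minima over them. Then a random set of $\poly(q,b,1/\eta)$ indices preserves the value within $\eta$, with probability $99/100$.
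\end{corollary}
\begin{proof}
We first show that, for every ground set, the expected value of a $k$-sample is within $\eta$ of the true value once $k\ge k_d(\eta)=\poly(q,b,1/\eta)$. The case $d=1$ is Proposition~\ref{prop:gap}, applied to $\varphi$ or $1-\varphi$.

For $d>1$ put $q'=k_{d-1}(\eta/3)$. For a $q'$-set $K$, let $\varphi'(K,F)$ be the value on $K$ when the outermost labeling is fixed to $F$. By induction, on every set of size at least $q'$ the original value is within $\eta/3$ of the optimum of $\varphi'$. Use this on $V$ and on the sample, and apply the case $d=1$ to $\varphi'$ with accuracy $\eta/3$. Concentration follows from Fact~\ref{fact:conc} as before.
\end{proof}

\section{Certificates and Distance Estimation}

An array of order $r$ with $b$-bit entries is a labeling: the label of $e$ lists the entries whose set of indices is exactly $e$, in the order inherited from $V$. Each label has at most $r^rb$ bits, and the correspondence is a bijection that commutes with restriction. Symmetric arrays, graphs and $r$-uniform hypergraphs are encoded in the same way with smaller alphabets. So the results below also hold when all arrays are taken from one of these classes.

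\subsection{Removing Certificates}

\begin{theorem}\label{thm:cert}
If $\cP$ has an $\eps$-verifier of size $q$ whose certificates have order $r$ and $b$-bit entries, then $\cP$ has a submatrix $\eps$-tester of size $O_r\big(q(q^rb)^{2^r}\big)$. If the verifier has perfect completeness, the tester has one-sided error.
\end{theorem}
\begin{proof}
Given $\bA$, let $\varphi(K,\bW_K)$ be the probability that the verifier accepts $(K,\bA_K,\bW_K)$. Then $\val_\varphi(V)\ge2/3$ if $\bA\in\cP$, and $\val_\varphi(V)\le1/3$ if $\bA$ is $\eps$-far. Draw $S$ of size $\kappa_r(q,r^rb,1/10)$. The subarray $\bA_S$ determines $\val_\varphi(S)$, and we accept if this value is at least $1/2$. Theorem~\ref{thm:main} shows that this is an $\eps$-tester. If $\val_\varphi(V)=1$, then $\val_\varphi(S)=1$ for every $S$, which gives the last claim.
\end{proof}

\subsection{Estimating the Distance}

We prove more generally that one can optimize over a testable property.

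\begin{definition}[Local Objective]
A \emph{local objective} of arity $s\ge r$ has, for each $s$-set $J\subseteq V$, a function $\ell_J$ from arrays on $J$ to $[0,1]$ with $|\ell_J(\bB)-\ell_J(\bB')|\le\dist(\bB,\bB')$. An algorithm that samples $S$ learns $\ell_J$ for all $J\subseteq S$. For an array $\bB$ on $U$, put $L(\bB)=\E_{J\in\binom Us}\ell_J(\bB_J)$. Let $\opt(U)$ be the infimum of $L$ over the members of $\cP$ on $U$.
\end{definition}

Averaging over $J$ gives $|L(\bB)-L(\bB')|\le\dist(\bB,\bB')$. For $s=r$ and $\ell_J=\dist(\bA_J,\cdot)$ we get $\opt(V)=\dist(\bA,\cP)$, which is Problem~\ref{prob:est}.

A \emph{hereditary} property consists of arrays on $V$ and on its subsets, has a member on $V$, and is closed under restriction. Its \emph{natural tester} of size $q$ accepts $\bA$ exactly when $\bA_K\in\cP$.

\begin{theorem}\label{thm:est}
Let $\cP$ be a property of arrays of order $r$ over an alphabet with at most $2^b$ symbols. Suppose it has a submatrix $\eps$-tester of size $q$. Fix a local objective of arity $s$. For a suitable absolute constant $C$, put $q'=s+q\lceil C\log(2/\eps)\rceil$, and let $S$ be a random set of size $k\ge\kappa_r(q',r^rb,\eps/2)$.
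\begin{enumerate}
\item[(a)] From the sample $S$ one can estimate $\opt(V)$ within $2\eps$, with probability $9/10$.
\item[(b)] If $\cP$ is hereditary and the tester is the natural one, then $|\opt(S)-\opt(V)|\le2\eps$ with probability $9/10$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Fact~\ref{fact:couple} and a majority vote, there is a submatrix $\eps$-tester of size $q'$ with error probability at most $\eps$. In case (b) we use the natural tester of size $q'$. It also has error at most $\eps$, since by heredity it accepts only if all the simulated runs accept. Let $\rej(K,\bB_K)$ be the rejection probability of this tester on the sample $K$, and define
\[
\cost(U)=\min_{\bB}\Big(L(\bB)+\E_{K\in\binom U{q'}}\rej(K,\bB_K)\Big),
\]
where $\bB$ ranges over \emph{all} arrays on $U$.

We claim that $|\cost(V)-\opt(V)|\le\eps$. An optimal $\bB^*\in\cP$ costs at most $\opt(V)+\eps$. If $\dist(\bB,\cP)<\eps$, then $L(\bB)\ge\opt(V)-\eps$. If $\bB$ is $\eps$-far, then its rejection term is at least $1-\eps\ge\opt(V)-\eps$. This proves the claim.

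Now consider the local program of arity $q'$ with payoff
\[
\varphi(K,\bB_K)=1-\tfrac12\big(L(\bB_K)+\rej(K,\bB_K)\big).
\]
Since $\E_KL(\bB_K)=L(\bB)$, we have $\cost(U)=2(1-\val_\varphi(U))$. By Theorem~\ref{thm:main}, $|\cost(S)-\cost(V)|\le\eps$ with probability $99/100$. The sample determines $\cost(S)$, which proves (a).

In case (b), a member of $\cP$ on $S$ has rejection term zero. So on the same event,
\[
\opt(S)\ge\cost(S)\ge\opt(V)-2\eps.
\]
In the other direction, $\opt(S)\le L(\bB^*_S)$ by heredity. The right side has mean $\opt(V)$, and it changes by at most $s/k$ when one index is replaced. By Fact~\ref{fact:conc}, it is at most $\opt(V)+\eps$ with probability $99/100$.
\end{proof}

\subsection{Convex Properties in the Bounded Entry Model}

In this subsection all matrices are symmetric with entries in $[-1,1]$, and $\rho(x,y)=|x-y|/2$. We write $\|\cdot\|_\infty$ for the largest absolute value of an entry.

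\begin{theorem}\label{thm:convex}
Let $\cP$ be a hereditary property whose members on each index set form a convex set. Suppose its natural tester of size $q$ is an $\eps$-tester. Suppose also that there are a matrix $\bC$ on $V$ and $\gamma\in(0,1]$ such that, for every $q$-set $K$, every real symmetric $\bN$ with $\|\bN-\bC_K\|_\infty\le\gamma$ lies in $\cP$. Then for every local objective of arity $s$, a random set $S$ of size $\tilde O\big((q+s)^9\log^4(2/\gamma)/\eps^8\big)$ satisfies $|\opt(S)-\opt(V)|\le7\eps$ with probability $9/10$.
\end{theorem}
\begin{proof}
We may assume $\eps\le1/7$. Let $\delta=\gamma\eps$, and let $\Sigma$ be a $\delta$-net of $[-1,1]$ with $O(1/\delta)$ points. Let $\cP^\delta$ consist of the matrices over $\Sigma$ that are within $\delta$ of a member of $\cP$ in $\|\cdot\|_\infty$. This property is hereditary. We show that its natural tester of size $q$ is a $3\eps$-tester.

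Let $\bB$ be a matrix over $\Sigma$ with $\Pr[\bB_K\in\cP^\delta]>1/3$, and put $\bB'=(1-\eps)\bB+\eps\bC$. If $\|\bB_K-\bN\|_\infty\le\delta$ with $\bN\in\cP$, then
\[
\bB'_K=(1-\eps)\bN+\eps\Big(\bC_K+\frac{1-\eps}{\eps}(\bB_K-\bN)\Big)
\]
is a convex combination of two members of $\cP$. Hence $\Pr[\bB'_K\in\cP]>1/3$, and so $\dist(\bB',\cP)<\eps$. Since $\dist(\bB,\bB')\le\eps$, rounding gives $\dist(\bB,\cP^\delta)<2\eps+\delta/2\le3\eps$, as required.

Theorem~\ref{thm:est}(b) now applies to $\cP^\delta$ with error $6\eps$. On each of $S$ and $V$, the optima over $\cP$ and $\cP^\delta$ differ by at most $\delta/2\le\eps/2$.
\end{proof}

\begin{corollary}[Semi-Definite Programs]\label{cor:sdp}
Let $\cP$ be the set of PSD matrices with entries in $[-1,1]$. For every local objective of arity $s$, a random set $S$ of size $\poly(s/\eps)$ satisfies $|\opt(S)-\opt(V)|\le\eps$ with probability $9/10$.
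\end{corollary}
\begin{proof}
We use the following form of the PSD testing theorem \cite[Corollary~1.2]{NV}. If $\|\bA-\bB\|_F^2\ge\theta n^2$ for every $\bB\in\cP$, then a random principal submatrix with $O(1/\theta)$ rows is PSD with probability at most $1/2$.

If $\dist(\bA,\cP)\ge\eps$, then Cauchy--Schwarz gives this hypothesis with $\theta=\eps^2$. Doubling the sample and using Fact~\ref{fact:couple}, we see that the natural tester of size $q=O(1/\eps^2)$ is an $\eps$-tester. Take $\bC=\mathbf I/2$ and $\gamma=1/(2q)$. A $q\times q$ perturbation with entries at most $\gamma$ has spectral norm at most $1/2$, so Theorem~\ref{thm:convex} applies. Finally, replace $\eps$ by $\eps/7$.
\end{proof}

\section{Lower bounds}\label{sec:lb}

Two examples show that Theorem~\ref{thm:est} must lose a power of $q$ and a power of $b$. Both use matrices with the Hamming metric. We fix a small constant $\eps$, and take $n$ to be a sufficiently large multiple of $10m$.

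In both properties every row is constant off the diagonal. This can be tested with $O(1/\eps)$ queries. Indeed, two independent off-diagonal entries of a random row differ with probability at least the distance to the nearest matrix with constant rows.

\begin{proposition}
There is a property over $m$ symbols with a submatrix $\eps$-tester of size $O(\sqrt m)$, for which estimating the distance within $2\eps$ needs size $\Omega(m/\log m)$.
\end{proposition}
\begin{proof}
The property is that rows are constant and each symbol fills $n/m$ rows. Test that the rows are $\eps/4$-close to constant, and that the law of a random entry is $\eps/4$-close to uniform in total variation. The second test takes $O(\sqrt m)$ samples \cite{Pan}. A matrix meeting both conditions is within $3\eps/4$ of the property. Fact~\ref{fact:canon} gives a submatrix tester.

Given a distribution $\mu$ on $[m]$, fill each row with an independent sample from $\mu$. As $n\to\infty$, the distance to the property converges in probability to the total variation distance between $\mu$ and the uniform law. A submatrix with $k$ rows can be simulated from $k$ samples of $\mu$. Estimating this total variation distance within a small constant needs $\Omega(m/\log m)$ samples \cite{VV,JHW}.
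\end{proof}

The next example follows the idea of Fischer and Fortnow \cite{FF} of storing a proof in a small part of the input.

\begin{proposition}
There is a property with $(m+2)$-bit entries and a submatrix $\eps$-tester of size $O(1)$, for which estimating the distance within $1/10$ needs size $\Omega(m)$.
\end{proposition}
\begin{proof}
A symbol is either a \emph{key} $w\in\mathbb F_2^m$ or a pair $(z,y)\in\mathbb F_2^m\times\mathbb F_2$. The property is that rows are constant and that, for some key $w$, at least $n/10$ rows equal $w$ and all others have the form $(z,\langle w,z\rangle)$.

The tester checks that the rows are $\eps/10$-close to constant. It samples $O(1)$ entries to find a key $w$, and rejects if there is none. It then checks by sampling that $w$ has frequency at least $1/10-\eps/10$, and that symbols inconsistent with $w$ have frequency at most $\eps/10$. A matrix meeting these conditions is within $\eps/2$ of the property.

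For the lower bound, fill the rows with pairs $(z_i,y_i)$, where the $z_i$ are independent and uniform. If $y_i=\langle w,z_i\rangle$ for one uniformly random $w$, the distance is at most $1/10$. If the $y_i$ are independent random bits, the distance is at least $2/5$ with probability tending to one. Any $m/2$ of the vectors $z_i$ are linearly independent except with probability $2^{-m/2}$. When they are, the corresponding rows have the same law in both cases.
\end{proof}

\section{Conclusion}

For submatrix algorithms on arrays of fixed order, testing, testing with a certificate, and distance estimation have polynomially related complexity, up to a constant factor in the accuracy. In particular, the polynomially testable graph properties are exactly the polynomially estimable ones.

We have not determined the exponents. For matrices, the best exponent of $q$ in Theorem~\ref{thm:est} lies between $2$ and $9$. For order $r$, each reduction roughly squares the label length, and we do not know whether an exponent exponential in $r$ is necessary. It also remains open whether Theorem~\ref{thm:convex} holds without the interior point $\bC$.

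\end{document}
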